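\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollaryC}{Corollary C}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hy}{\mathbb{H}^2}
\newcommand{\Sp}{\mathbb{S}^2}
\newcommand{\fix}{\operatorname{fix}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\dom}{\operatorname{dom}}

\title{Transitivity and topological mixing on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a spectral decomposition theorem for transitive surface homeomorphisms. If a transitive homeomorphism of a compact surface $S$ has more than $\chi(S)$ periodic points, then it cyclically permutes finitely many regions covering $S$, and the return map to each of them is topologically mixing. The bound is sharp, and it holds automatically when $\chi(S)<0$. No assumption is made on smoothness, invariant measures, entropy or isotopy class. We also prove that a transitive orientation preserving homeomorphism of the sphere with three fixed points is topologically mixing.
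\end{abstract}

\maketitle

\section{Introduction}

A homeomorphism $f$ is \emph{transitive} if, for all non-empty open sets $U$ and $V$, the set $f^n(U)$ meets $V$ for some $n\geq1$. It is \emph{(topologically) mixing} if this happens for all large $n$. Between the two lie \emph{total transitivity} (all powers of $f$ are transitive) and \emph{weak mixing} ($f\times f$ is transitive). These four properties are distinct in general. In a few settings, however, a transitive system is known to be mixing up to a finite cyclic permutation: hyperbolic basic sets \cite{Bo}, maps of the interval and maps of graphs with a periodic point \cite{BM,Bl}, and $C^1$-generic diffeomorphisms \cite{AC}. In all of them periodic points are dense.

For surface homeomorphisms, transitivity together with very few periodic points already has strong consequences. Le Calvez and Tal \cite{LT1,LT2} showed that a transitive homeomorphism of $\Sp$ with three periodic orbits has a topological horseshoe. Nunes and Tal \cite{NT} obtained horseshoes for transitive homeomorphisms of $\T^2$ from two different periods in the identity class, and from one periodic point in a Dehn twist class. A horseshoe says nothing about the dynamics in a given open set, and mixing has been obtained only under additional chaotic hypotheses. Addas-Zanata \cite{AZ} proved it for transitive $C^{1+\epsilon}$ diffeomorphisms of $\T^2$ whose rotation set, or vertical rotation set, has interior. Garc\'ia-Sassi and Tal \cite[Theorem D]{GT1} removed the smoothness in the identity class. More recently \cite{GT2} they showed that, in positive genus, a homeomorphism which is pseudo-Anosov relative to a finite set has a mixing monotone factor.

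We show that none of these hypotheses is needed. We begin with the sphere.

\begin{theoremA}
A transitive orientation preserving homeomorphism of $\Sp$ with at least three fixed points is topologically mixing.
\end{theoremA}

The main result covers every compact surface and every isotopy class. We write $\per(f)$ for the set of periodic points of $f$, which may be infinite.

\begin{theoremB}
Let $S$ be a compact connected surface, orientable or not, possibly with boundary. Let $f$ be a transitive homeomorphism of $S$ such that
\[\#\per(f)>\chi(S).\]
Then there are $m\geq1$ and a set $X$, equal to the closure of its interior, such that $X,f(X),\dots,f^{m-1}(X)$ cover $S$ and have disjoint interiors, $f^m(X)=X$, and $f^m|_X$ is topologically mixing.
\end{theoremB}

The hypothesis asks for three periodic points on the sphere, for one on the torus, and for nothing when $\chi(S)<0$. Equality cannot be allowed. Minimal translations of $\T^2$, and Anosov--Katok diffeomorphisms of the sphere, the disk and the annulus \cite{FK}, are transitive, have exactly $\chi(S)$ periodic points, and have iterates converging to the identity. The integer $m$ is needed too, as one sees by doubling a mixing homeomorphism of the disk and exchanging the hemispheres. Note that Theorem B applies to maps of zero entropy, such as the time-one maps of irrational flows with stops described in \cite{NT}, which may have a single periodic point.

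\begin{corollaryC}
Let $f$ be a homeomorphism of a compact connected surface $S$ with $\#\per(f)>\chi(S)$; for instance, any homeomorphism of a closed orientable surface of genus at least two.
\begin{enumerate}
\item Total transitivity, weak mixing and topological mixing are equivalent for $f$.
\item If $f$ is transitive, then it is not semi-conjugate to an irrational rotation of the circle.
\item If all points outside a finite set have dense orbits, then $f$ is topologically mixing.
\end{enumerate}
\end{corollaryC}

The proofs produce, inside iterates of any open set, one path whose future is stretched and one whose past is stretched, in such a way that the two must cross at all large times. The main tool is Le Calvez's transverse foliation, combined with rotation theory and prime ends. Section \ref{sec:prelim} collects preliminaries. In Section \ref{sec:fol} we prove a criterion for mixing in terms of transverse foliations. Sections \ref{sec:A} and \ref{sec:B} contain the proofs of Theorems A and B.

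\section{Preliminaries}\label{sec:prelim}

Except in the final step of Section \ref{sec:end}, surfaces are connected, oriented and without boundary, and homeomorphisms preserve orientation. A set is \emph{periodic} if it is invariant under some power.

A transitive homeomorphism is non-wandering. The powers of a non-wandering homeomorphism are non-wandering, so the components of its periodic open sets are periodic. Such a map is transitive if and only if all its non-empty invariant open sets are dense. A point is \emph{generic} if its forward and backward orbits are both dense. If $f$ is transitive, generic points are dense, and they all belong to
\[\Omega(U)=\bigcup_{n\in\Z}f^n(U)\]
whenever $U$ is open and non-empty.

We say that $U$ is \emph{eventually returning} if $f^n(U)\cap U\neq\emptyset$ for all large $n$. A transitive map is mixing if every non-empty open set contains an eventually returning one: given $V$ and $W$, look inside a non-empty set $V\cap f^{-k}(W)$. A homeomorphism is also mixing if one of its powers is, or if its restriction to a dense invariant open set is.

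\subsection{Pieces and ends}

\begin{definition}
A \emph{piece} of $f$, of period $k\geq 1$, is a non-empty connected open set $O$ such that $O,\dots,f^{k-1}(O)$ are pairwise disjoint, $f^k(O)=O$, and $f_O=f^k|_O$ is transitive. The piece is \emph{mixing} if $f_O$ is mixing.
\end{definition}

A piece of $f_O$ is a piece of $f$.

\begin{lemma}\label{lem:piece}
If $f$ is transitive, every non-empty periodic open set $W$ contains a piece.
\end{lemma}
\begin{proof}
The union of the iterates of $\partial W$ is closed, nowhere dense and invariant. By transitivity, the components of its complement form one finite cycle, with transitive return maps. One of them lies in $W$.
\end{proof}

We recall some standard facts about a connected open subset $O$ of a closed surface $S$; see \cite{Ri,Ma,KLN}. Adding the ends to $O$ gives a closed surface $\widehat O$ of the same genus, and $\widehat O\setminus O$ is totally disconnected. The \emph{impression} $Z(e)$ of an end $e$ is the intersection of the closures in $S$ of its neighborhoods in $O$. It is a continuum. Each component of $S\setminus O$ contains the impressions of a finite, non-zero number of ends. All but finitely many components are \emph{cellular}, that is, have a basis of neighborhoods which are closed disks, and a cellular component corresponds to exactly one end.

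If $O$ is a piece, $f_O$ extends to a transitive homeomorphism $\hat f_O$ of $\widehat O$. Removing a closed totally disconnected set from a surface changes neither connectedness nor genus. Hence a piece $O'$ of $\hat f_O$ gives a piece $O'\cap O$ of $f$ of the same genus, which is mixing if $O'$ is.

\begin{lemma}\label{lem:ends}
Let $O$ be a piece of a non-wandering homeomorphism $f$ of a closed surface $S$.
\begin{enumerate}
\item If $f$ has a periodic point, so does $\hat f_O$.
\item If $\widehat O$ is a sphere and $\hat f_O$ has at most two periodic points, then there is a piece $A$ with $\overline A=\overline O$ which is an open annulus without periodic points, and $f_A$ fixes its ends.
\end{enumerate}
\end{lemma}
\begin{proof}
A periodic point lies in $O$ or in a periodic component of $S\setminus O$, and the ends corresponding to such a component are periodic. This gives (1).

By Brouwer's theory, a non-wandering homeomorphism of the sphere has at least two fixed points. So in (2) there are exactly two periodic points, both fixed. Remove from $S$ the periodic components of $S\setminus O$ and the periodic points in $O$, and call the result $A$. The remaining components of $S\setminus O$ are non-periodic, hence cellular. Collapsing them turns $A$ into $\widehat O$ minus the two fixed points, so $A$ is an annulus by Moore's theorem. A component of $A\setminus\overline O$ would be periodic and contained in a non-periodic component of $S\setminus O$. Hence $A\subset\overline O$, and $A$ is a piece.
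\end{proof}

\subsection{Rotation theory and prime ends}

Let $g$ be a homeomorphism of an open annulus, isotopic to the identity, with a chosen lift. The rotation number of a recurrent point is the limit, if it exists, of its average lifted displacement along its returns to compact sets. We say that $g$ is \emph{twisting} if it has two periodic points with different rotation numbers. We use the following five results.

\begin{theorem}[\cite{Fr,L1}]\label{thm:PB}
Suppose that no power of $g$ sends an essential simple loop off itself, as is the case if $g$ is non-wandering. If two recurrent points have rotation numbers $\alpha<\beta$, then every rational in $(\alpha,\beta)$ is the rotation number of a periodic point.
\end{theorem}

\begin{theorem}[\cite{L2,L3}]\label{thm:LC}
Let $g$ be a non-wandering homeomorphism of $\Sp$ of infinite order. Either $g$ has periodic points of arbitrarily large period, or it is an irrational pseudo-rotation. In the latter case it has exactly two periodic points, both fixed, and all recurrent points in the complementary annulus have the same irrational rotation number.
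\end{theorem}

\begin{theorem}[{\cite[Corollary 2]{KLT}}]\label{thm:triple}
For a non-wandering homeomorphism of $\Sp$, a point in the boundary of three pairwise disjoint invariant open disks is fixed.
\end{theorem}

An isolated end whose impression is not a point can be compactified by a circle of prime ends. A homeomorphism of the ambient surface which preserves the open set and the end extends to this circle.

\begin{theorem}[{\cite[Theorems A and B, and Section 7]{KLN}}]\label{thm:KLN}
Let $g$ be a non-wandering homeomorphism of a closed surface $S$.
\begin{enumerate}
\item If $S=\Sp$ and an invariant open disk has two fixed points in its boundary, then its prime ends rotation number is $0$.
\item Let $e$ be a fixed end of an invariant open annulus, with irrational prime ends rotation number. Then either $Z(e)$ contains no periodic point, or it is cellular and contains exactly one.
\end{enumerate}
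\end{theorem}

\begin{theorem}[\cite{Ko}]\label{thm:Ko}
Let $g$ be a non-wandering homeomorphism of a closed surface $S$. An invariant continuum $K\neq S$ without periodic points is annular: it has an open annular neighborhood $V$ such that $V\setminus K$ consists of two annuli.
\end{theorem}

We draw two consequences.

\begin{lemma}\label{lem:disk}
Let $g$ be a non-wandering homeomorphism of an open annulus, isotopic to the identity, and let $\Delta$ be a periodic open disk. All periodic points in $\overline\Delta$ have the same rotation number.
\end{lemma}
\begin{proof}
Given two such points, pass to a power which fixes them and preserves $\Delta$. Let $G$ be the lift preserving the lifts of $\Delta$, and let $T$ generate the deck group. Suppose that $z\in\overline\Delta$ has a lift $\tilde z$ with $G(\tilde z)=T^p(\tilde z)$, where $p\neq0$. The map induced by $G$ on the finite covering $\R^2/T^{3p}$ is non-wandering. In this covering some lift $z'$ of $z$ lies in the closure of a lift $\Delta'$ of $\Delta$. By invariance, so do $T^p(z')$ and $T^{2p}(z')$. Thus the non-fixed point $z'$ is in the boundary of $\Delta'$, $T^{-p}(\Delta')$ and $T^{-2p}(\Delta')$. After adding the two ends, this contradicts Theorem \ref{thm:triple}.
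\end{proof}

\begin{lemma}\label{lem:circle}
Let $g$ be a transitive homeomorphism of an open annulus $A$, isotopic to the identity. Suppose that $g$ extends to a circle compactifying one end, with rational rotation number $\rho$ on this circle. Then $g$ is twisting, or it has a periodic point in $A$ with rotation number $\rho$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:LC}, $A$ contains a periodic point or a recurrent point with irrational rotation number. Suppose that its rotation number is not $\rho$. Attach a collar $\T^1\times[0,\infty)$ to the circle and extend $g$ as a product with the identity. An essential loop disjoint from its image under a power would bound, with this image, a wandering annulus. That annulus would lie in the collar, which is impossible because heights are preserved there. Theorem \ref{thm:PB} now gives periodic points with infinitely many rotation numbers other than $\rho$, and they lie in $A$.
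\end{proof}

\section{Transverse foliations and mixing}\label{sec:fol}

\subsection{Maximal isotopies and transverse foliations}

For an isotopy $I$ from the identity to $g$, let $\fix(I)$ be the set of points fixed throughout, and let $\dom(I)$ be its complement. By \cite{BCL}, every such isotopy $I_0$ is homotopic relative to $\fix(I_0)$ to a \emph{maximal} isotopy $I$. This means that, on the universal covering of each component $D$ of $\dom(I)$, the lift $F$ of $g$ given by $I$ has no fixed point. This covering is a plane, and $F$ commutes with the deck transformations. By \cite{L1}, $\dom(I)$ carries an oriented foliation such that the trajectory of every point under $I$ is homotopic in $\dom(I)$, with fixed endpoints, to a positively transverse path.

A \emph{half-plane} is the closure of one side of a properly embedded line. A leaf $\phi$ of the lifted foliation bounds a left half-plane $L(\phi)$ and a right half-plane $R(\phi)$, with
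\[F(L(\phi))\subset\operatorname{int}L(\phi),\qquad F^{-1}(R(\phi))\subset\operatorname{int}R(\phi).\]
Let $\phi_z$ be the leaf through $z$. Write $\phi<\phi'$ if a positively transverse path goes from $\phi$ to $\phi'$. This is a partial order, it is an open condition on the pair of leaves, and $\phi_z<\phi_{F(z)}$. If $\phi<\phi'$, then $L(\phi')\subset\operatorname{int}L(\phi)$. The path meets exactly $\phi$, $\phi'$ and the leaves which separate them, each once. These leaves form an interval $[\phi,\phi']$.

Openness gives the following fact, and its analogue for backward orbits; compare \cite[Lemma 17]{LT1}.

\begin{lemma}\label{lem:visit}
Suppose that $\delta_k^{-1}F^{n_k}(x)\to z$, where the $\delta_k$ are deck transformations. If $\phi_{F^{-N}(z)}<\phi<\phi_{F^N(z)}$, then $\phi_{F^{n_k-N}(x)}<\delta_k\phi<\phi_{F^{n_k+N}(x)}$ for all large $k$.
\end{lemma}

We also need a standard property of a positively transverse loop $\Gamma$ of a singular foliation of $\Sp$ \cite{L1,LT1}. Let $w$ be the winding number function of $\Gamma$ on $\Sp\setminus\Gamma$, defined up to an additive constant. It is bounded, and with a suitable sign convention it increases each time a leaf crosses $\Gamma$. Together with the Poincar\'e--Bendixson theorem, this gives:

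\begin{lemma}\label{lem:wind}
A leaf $\phi$ which meets $\Gamma$ does so finitely many times. Its limit sets miss $\Gamma$, and $w(\alpha(\phi))<w(\omega(\phi))$. Each limit set contains a singularity or is a closed leaf, and both disks bounded by a closed leaf contain singularities.
\end{lemma}

\subsection{A criterion for mixing}

Two disjoint half-planes $L_1,L_2$ are separated by a strip with two ends, and a half-plane disjoint from both tends to exactly one of these ends. Given four pairwise disjoint half-planes, we say that $\{L_1,L_2\}$ and $\{R_1,R_2\}$ are \emph{linked} if $R_1$ and $R_2$ tend to different ends of the strip. Equivalently, the two pairs alternate in the cyclic order at infinity. The relation is symmetric and persists when the half-planes are replaced by smaller ones. By the Jordan curve theorem, for linked pairs:
\begin{equation}\label{eq:cross}
\begin{gathered}
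\text{a path from $L_1$ to $L_2$ which avoids $R_1\cup R_2$ meets}\\
\text{every path from $R_1$ to $R_2$ which avoids $L_1\cup L_2$.}
\end{gathered}
\end{equation}
Crossings of this kind underlie the forcing theory of \cite{LT1}.

Let $g$ be a transitive homeomorphism of a surface $M$, and let $U\subset M$ be open and non-empty. Let $F$ be a homeomorphism of the plane, and let $p$ be a local homeomorphism from an $F$-invariant open set to $M$ with $p\circ F=g\circ p$. We call $x$ \emph{generic} if $p(x)$ is. A \emph{$U$-path} is a path with generic endpoints whose projection lies in a single set $g^i(U)$. By compactness, two generic points of a connected open set $Y\subset p^{-1}(\Omega(U))$ are joined by a \emph{chain}, that is, a finite concatenation of $U$-paths in $Y$. To prove that $U$ is eventually returning, it suffices to find $U$-paths $\alpha,\beta$ such that the projections of $F^a(\alpha)$ and $F^{-b}(\beta)$ meet for all large $a$ and $b$.

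\begin{proposition}\label{prop:crit}
In this setting, fix a foliation of the plane and a connected open set $Y\subset p^{-1}(\Omega(U))$. Suppose that each generic $x\in Y$ is given non-increasing sequences $L_n(x)$ and $R_n(x)$ of half-planes bounded by leaves, such that:
\begin{enumerate}
\item $L_n(x)$ is forward invariant and meets the forward orbit of $x$, while $R_n(x)$ is backward invariant and meets the backward orbit of $x$;
\item for generic $x,y\in Y$ and compact $K\subset Y$, the sets $L_n(x)$, $R_n(y)$ and $K$ are pairwise disjoint for large $n$;
\item some pair $\{L_n(x_1),L_n(x_2)\}$ is linked with some pair $\{R_n(y_1),R_n(y_2)\}$.
\end{enumerate}
Then $U$ is eventually returning.
\end{proposition}
\begin{proof}
Join $y_1$ to $y_2$ by a chain in $Y$. For large $n$, the half-plane $R_n(y)$ of every vertex $y$ of the chain is disjoint from $L_n(x_1)\cup L_n(x_2)$, and so tends to one end of the strip between them. The first and last vertices give different ends, hence so do two consecutive vertices. The half-planes of these two are not nested, they are bounded by leaves, and they do not cover the plane, so they are disjoint. We may therefore assume in (3) that $y_1,y_2$ are the endpoints of a $U$-path $\beta\subset Y$. Repeating the argument, we may also assume that $x_1,x_2$ are the endpoints of a $U$-path $\alpha\subset Y$.

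Increase $n$ so that the four half-planes miss $\alpha\cup\beta$. By (1), for all large $a$ the path $F^a(\alpha)$ joins $L_n(x_1)$ to $L_n(x_2)$ and avoids $R_n(y_1)\cup R_n(y_2)$. The symmetric statement holds for $F^{-b}(\beta)$. The two paths meet by \eqref{eq:cross}.
\end{proof}

\subsection{Homeomorphisms isotopic to the identity}

\begin{proposition}\label{prop:id}
Let $g$ be a transitive homeomorphism of a closed surface, with a maximal isotopy $I$, and let $D=\dom(I)$. Suppose that every non-empty invariant open set $W\subset D$ is connected and that $\pi_1(W)$ has non-abelian image in $\pi_1(D)$. Then $g$ is mixing.
\end{proposition}
\begin{proof}
The set $D$ is dense, and it is a hyperbolic surface. Let $p$ be its universal covering and let $F$ be the lift given by $I$. Fix a non-empty open set $U\subset D$ and a component $Y$ of $p^{-1}(\Omega(U))$. The stabilizer $\Pi$ of $Y$ in the deck group is non-abelian, so it contains two hyperbolic elements whose axes cross. Both $Y$ and $F(Y)$ are $\Pi$-invariant. A path in $Y$ invariant under the first element meets a path in $F(Y)$ invariant under the second. Hence $F(Y)=Y$. In particular, if $x,z\in Y$ in Lemma \ref{lem:visit}, then $\delta_k\in\Pi$ for large $k$.

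For generic $x$ put $L_n(x)=L(\phi_{F^n(x)})$ and $R_n(x)=R(\phi_{F^{-n}(x)})$. Condition (1) of Proposition \ref{prop:crit} is clear. We verify the other two. Each statement below has a symmetric one, obtained by reversing time.

\smallskip
\emph{Step 1: $\bigcap_nL_n(x)=\emptyset$.} (The phenomenon excluded here is called accumulation in \cite{GLP}.) Otherwise let $z$ be a boundary point of this closed saturated set. Take a short compact transversal with $z$ in its interior, whose interval of leaves $J$ lies strictly between $\phi_{F^{-1}(z)}$ and $\phi_{F(z)}$. For large $n$ the leaves $\phi_{F^n(x)}$ belong to $J$, and they increase to $\phi_z$. Since $x$ is generic, Lemma \ref{lem:visit} gives $n_k\to\infty$ and deck transformations $\delta_k$ with
\[\delta_kJ\subset[\phi_{F^{n_k-1}(x)},\phi_{F^{n_k+1}(x)}]\subsetneq J.\]
We may assume that these intervals are pairwise disjoint. The non-trivial element $\delta_1$ maps $J$ into itself, so it fixes a leaf of $J$, which projects to a closed leaf. Each $\delta_kJ$ contains a lift of this closed leaf. This is absurd, since a compact transversal meets a closed leaf finitely many times.

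\smallskip
\emph{Step 2: condition (2).} Consider two decreasing sequences $H_n,H'_n$ of half-planes bounded by leaves, each with empty intersection. For fixed $n$ and large $m$, the saturated set $H'_m$ misses the leaf $\partial H_n$. So it lies in the interior of $H_n$ or is disjoint from $H_n$. Hence the sequences are either eventually disjoint or \emph{equivalent}, meaning that every term of each contains a term of the other in its interior.

The sequences $L_n(x)$ and $R_n(y)$ are not equivalent. Indeed, if $L_n(x)\subset R_m(y)\subset\operatorname{int}L_0(x)$, then $x\in R_m(y)$ by backward invariance, whereas $x\in\partial L_0(x)$. With Step 1, this proves (2).

\smallskip
\emph{Step 3: there are generic $x_1,x_2\in Y$ and $N$ with $L_N(x_1)\cap L_N(x_2)=\emptyset$.} Suppose instead that all the sequences $L_n(x)$, with $x\in Y$ generic, are equivalent. Consider the rays of leaves
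\[r(x)=\bigcup_{n\geq1}[\phi_x,\phi_{F^n(x)}]\cong[0,\infty).\]
For generic $x,y\in Y$, the transverse trajectory of $x$ crosses $\partial L_m(y)$ for all large $m$. So $r(x)$ and $r(y)$ have a common tail, and they coincide beyond any common leaf. Fix $r=r(x)$. As $\delta r=r(\delta x)$, the group $\Pi$ acts on the germ of $r$ at infinity by increasing homeomorphisms.

We claim that no $T\in\Pi\setminus\{1\}$ fixes a leaf $\phi\in r$. If it did, $p(\phi)$ would be a closed leaf and $T$ would preserve the tail $[\phi,\infty)$ of $r$. The lifts of $p(\phi)$ in this tail form a closed discrete set, so $T$ fixes each of them. By Lemma \ref{lem:visit} with $z=x$, one of them is $\delta\phi>\phi$ with $\delta\in\Pi$. Then $T$ and $\delta^{-1}T\delta$ both belong to the cyclic stabilizer of $\phi$. In a torsion-free Fuchsian group this forces $T$ and $\delta$ into a common cyclic subgroup. So a non-zero power of $\delta$ fixes $\phi$, contradicting $\phi<\delta\phi$.

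Each non-trivial element of $\Pi$ thus moves all sufficiently distant leaves of $r$ in the same direction. This defines a bi-invariant total order on $\Pi$. Let $\gamma,\delta$ be positive, and take $\phi\in r$ such that both map $[\phi,\infty)$ into itself. Since $\gamma$ fixes no leaf, $\gamma^k\phi>\delta\phi$ for some $k$. Then $\delta^{-1}\gamma^k$ maps $[\phi,\infty)$ strictly into itself and fixes no leaf, so it is positive. The order is therefore Archimedean, and $\Pi$ is abelian by H\"older's theorem. This is a contradiction.

\smallskip
\emph{Step 4: condition (3).} Let $y\in Y$ be generic and $n\geq0$. The backward orbit of $p(y)$ accumulates on $p(x_1)$. By Lemma \ref{lem:visit} there is $\delta\in\Pi$ with $\delta(\partial L_N(x_1))<\partial R_n(y)$. Then $\delta L_N(x_1)$ contains the complement of $R_n(y)$, and so
\[L_N(\delta x_2)=\delta L_N(x_2)\subset R_n(y).\]
Thus every half-plane of the family $R$ contains one of the family $L$, and symmetrically.

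In particular $R_n(y)$ contains some $L_k(x)$. By (2) we may take $k\geq n$ so large that $L_k(x)$ misses $R_k(y)$. In turn $L_k(x)$ contains some $R_m(y')$. So every half-plane of the family $R$ contains two disjoint ones, and hence four. List these four in cyclic order, and replace the second and the fourth by half-planes of the family $L$ contained in them. After increasing the indices to a common value we obtain (3).

By Proposition \ref{prop:crit}, every non-empty open set $U\subset D$ is eventually returning.
\end{proof}

\section{Proof of Theorem A}\label{sec:A}

\begin{lemma}\label{lem:slice}
Let $h$ be a transitive homeomorphism of $\Sp$ fixing two points $a,b$. If $h$ is not totally transitive, it has a piece $\Delta\subset\Sp\setminus\{a,b\}$ which is an open disk.
\end{lemma}
\begin{proof}
Some non-empty periodic open set is not dense. By Lemma \ref{lem:piece} there is a piece $O$ of period at least $2$ in the annulus $\Sp\setminus\{a,b\}$. It contains no essential simple loop, since such a loop would be disjoint from its image. So the union $\Delta$ of $O$ with the compact components of its complement in the annulus is an open disk. Two iterates of $\Delta$ are disjoint or nested, and nested iterates are equal by periodicity. As $h$ is transitive, $\Delta$ is a piece.
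\end{proof}

\begin{proposition}\label{prop:twist}
A transitive homeomorphism $h$ of $\Sp$ which fixes $a,b$ and is twisting on $\Sp\setminus\{a,b\}$ is mixing.
\end{proposition}
\begin{proof}
If a disk $\Delta$ as in Lemma \ref{lem:slice} existed, every periodic orbit would meet $\overline\Delta$, contradicting Lemma \ref{lem:disk}. So $h$ is totally transitive, and all its non-empty periodic open sets are dense and connected. By Theorem \ref{thm:PB}, some power $g$ of $h$ fixes three points $z_1,z_2,z_3$ with different rotation numbers. Any orientation preserving homeomorphism fixing three points of $\Sp$ is isotopic to the identity relative to them. So $g$ has a maximal isotopy $I$ fixing $z_1,z_2,z_3$.

Let $W\subset\dom(I)$ be non-empty, open and $g$-invariant. We claim that the $z_i$ lie in different components of $\Sp\setminus W$. Suppose that a component $K$ contains $z_1$ and $z_2$. Then $\Sp\setminus K$ is a dense invariant open disk in the annulus $\Sp\setminus\{z_1,z_2\}$. By Lemma \ref{lem:disk}, $a$ and $b$ have the same rotation number in that annulus. Up to sign, the difference of these two numbers is the winding number about $0$ of the loop of cross-ratios
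\[t\longmapsto\frac{(g_t(a)-g_t(z_1))(g_t(b)-g_t(z_2))}{(g_t(a)-g_t(z_2))(g_t(b)-g_t(z_1))},\]
where $(g_t)$ is an isotopy from the identity to $g$. One sees this by normalizing the isotopy with M\"obius maps. The expression is unchanged when $(a,b)$ and $(z_1,z_2)$ are exchanged. So $z_1$ and $z_2$ have the same rotation number in $\Sp\setminus\{a,b\}$, a contradiction.

By Alexander duality, $H_1(W)$ maps onto $H_1(\Sp\setminus\{z_1,z_2,z_3\})=\Z^2$. The image of $\pi_1(W)$ in the free group $\pi_1(\dom(I))$ is therefore non-cyclic, hence non-abelian. Proposition \ref{prop:id} shows that $g$ is mixing, and so is $h$.
\end{proof}

\begin{proof}[Proof of Theorem A]
Let $h$ be the homeomorphism and let $I$ be a maximal isotopy fixing at least three points. By Theorem \ref{thm:LC} there is a periodic point $z$ which is not fixed. Its closed trajectory is homotopic in $\dom(I)$ to a transverse loop. By Lemma \ref{lem:wind}, the winding number function of this loop takes different values at two points $a,b\in\fix(I)$. For the lift given by $I$, the point $z$ has non-zero rotation number in $\Sp\setminus\{a,b\}$, while a third point of $\fix(I)$ has rotation number zero. Proposition \ref{prop:twist} applies.
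\end{proof}

The following consequence is the reason why the decomposition in Theorem B is finite.

\begin{proposition}\label{prop:sphere}
A transitive homeomorphism $h$ of $\Sp$ with at least three periodic points has a mixing piece.
\end{proposition}
\begin{proof}
If $h$ is totally transitive, apply Theorem A to a power. Otherwise take two fixed points $a,b$ and the disk $\Delta$ of Lemma \ref{lem:slice}. The iterates of $\overline\Delta$ cover the sphere, so $a,b\in\partial\Delta$. By Theorem \ref{thm:KLN}(1), the prime ends rotation number of $h_\Delta$ is $0$.

If $h_\Delta$ has at least two fixed points in $\Delta$, then Theorem A applies on the sphere $\widehat\Delta$. Otherwise it has exactly one, say $c$. On the annulus $\Delta\setminus\{c\}$ choose the lift with rotation number $0$ on the circle of prime ends. This lift has no fixed point, so by Brouwer's theorem it has no periodic point. Lemma \ref{lem:circle} shows that $h_\Delta$ is twisting on $\Delta\setminus\{c\}$, and Proposition \ref{prop:twist} applies on $\widehat\Delta$.
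\end{proof}

\section{Proof of Theorem B}\label{sec:B}

We say that a transitive homeomorphism of a closed surface $\Sigma$ of positive genus is \emph{full} if all its pieces have the same genus as $\Sigma$. Such maps will arise from pieces of minimal genus.

\begin{lemma}\label{lem:full}
If $g$ is full, then all its powers are full. Every non-empty periodic open set $W$ is connected and dense, and its preimage $\widetilde W$ in the universal covering is connected. More precisely, there is $d>0$ such that the $d$-neighborhood of any path with endpoints in $\widetilde W$ contains a path in $\widetilde W$ with the same endpoints.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:piece}, each component of $W$ has the genus of $\Sigma$. Two connected open sets of this genus intersect, because both carry all of $H_1(\Sigma)$. Hence $W$ is connected and dense, and the powers of $g$ are transitive and full. Moreover $\Sigma\setminus W$ lies in the interior of a finite union of disjoint closed disks. A point of $W$ in one of these disks can be joined to the boundary of the disk inside its intersection with $W$. So any path can be rerouted around the lifts of the disks, and these lifts have bounded diameter.
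\end{proof}

\begin{proposition}\label{prop:full}
Let $g$ be a full homeomorphism of $\Sigma$. If $\Sigma$ is a torus, assume that $g$ has a periodic point. Then $g$ is mixing.
\end{proposition}

Suppose first that $\Sigma$ is hyperbolic, with universal covering $\Hy$. We may replace $g$ by a power. By the Nielsen--Thurston classification \cite{CB} we can assume that $g$ is isotopic to the identity, or that its class has an invariant pseudo-Anosov component, or that it is isotopic to a non-trivial product of powers of Dehn twists along disjoint simple closed geodesics. In the first case Proposition \ref{prop:id} applies, because $\pi_1(W)\to\pi_1(\Sigma)$ is onto by Lemma \ref{lem:full}.

In the other two cases we fix a non-empty open set $U$ and prove that it is eventually returning. We write $\widetilde\Omega$ for the preimage of $\Omega(U)$ in $\Hy$, which is connected. The torus is treated in Section \ref{sec:torus}.

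\subsection{A pseudo-Anosov component}

The estimates here are those of Handel's global shadowing \cite{Ha}. The map $g$ is isotopic to a homeomorphism preserving two minimal measured geodesic laminations, stable and unstable, which cross each other. Let $G$ and $\Phi$ be corresponding lifts of $g$ and of this homeomorphism. Let $d^u(x,y)$ be the measure of the set of lifted stable leaves separating $x$ from $y$, and define $d^s$ in the same way with unstable leaves. The map $\Phi$ multiplies these pseudo-distances by $\kappa>1$ and $\kappa^{-1}$ respectively. For both of them, $G^{\pm1}$ is within some constant $C$ of $\Phi^{\pm1}$. Fix $M>C/(1-\kappa^{-1})$, so that $\kappa M-C>M$.

Join two generic points with $d^u$-distance greater than $2M$ by a chain. The $d^u$-distance between their images under $G^n$ tends to infinity, while the number of $U$-paths in the image chain is constant. So there is a $U$-path $\alpha$ whose endpoints satisfy $d^u(x_1,x_2)>2M$.

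The stable leaves which separate $x_1$ from $x_2$ and are at $d^u$-distance greater than $M$ from both have positive measure. Choose two of them, $\ell_1$ and $\ell_2$, at positive $d^u$-distance but so close that a segment $u$ of an unstable leaf joins them. Number them so that $\ell_i$ is nearer to $x_i$. Since $\kappa M-C>M$, induction shows that $G^a(x_i)$ stays beyond $\Phi^a(\ell_i)$, at $d^u$-distance greater than $M$, for all $a\geq0$. Moreover, for large $a$ and all $z\in\alpha$, $z'\in u$,
\begin{equation}\label{eq:shadow}
d^s(G^a(z),\Phi^a(z'))\leq\kappa^{-a}d^s(z,z')+\frac{C}{1-\kappa^{-1}}<M.
\end{equation}
Reversing time gives a $U$-path $\beta$, unstable leaves $m_1,m_2$ and a stable segment $s$ with the symmetric properties.

By minimality, any two sufficiently long leaf segments of the two laminations cross in $\Sigma$. Hence, for all large $a$ and $b$, there is a deck transformation $\delta$ such that the middle thirds, in measure, of $\Phi^a(u)$ and $\delta\Phi^{-b}(s)$ cross at a point $o$. Let $P$ be the open strip between the leaves $\Phi^a(\ell_i)$, and let $Q$ be the open strip between the leaves $\delta\Phi^{-b}(m_i)$.

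For large $b$, the strip $Q$ contains all points within $d^s$-distance $M$ of $o$. By \eqref{eq:shadow} it contains $G^a(\alpha)$ and $\Phi^a(u)$. By convexity, the first of these paths can be deformed to the second inside $Q$, with endpoints staying outside $P$. Likewise $\delta G^{-b}(\beta)$ can be deformed to $\delta\Phi^{-b}(s)$ inside $P$, with endpoints staying outside $Q$. These deformations preserve the algebraic intersection number, which is therefore $\pm1$. So $G^a(\alpha)$ meets $\delta G^{-b}(\beta)$, and $U$ is eventually returning.

\subsection{Dehn twists}

As in \cite{L3}, we work in an annular covering. Co-orient one of the twisting geodesics and call its lifts \emph{walls}. A wall $\ell$ has a signed distance function $s_\ell$ and bounds half-planes $H^\pm(\ell)=\{\pm s_\ell\geq0\}$. The walls form a locally finite family, and distinct walls are a definite distance apart. A lift $G$ of $g$ acts on $\partial\Hy$, and hence on the set of co-oriented walls. We denote this action by $\ell\mapsto G\ell$.

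Fix a wall $\ell_0$. We may assume that the power of $g$ was chosen so that the twisting number along the chosen geodesic is even. There are then a deck transformation $T$ with axis $\ell_0$, not necessarily primitive, and a lift $G$ commuting with $T$, whose translation number relative to $T$ is $\pm1$ on the arc at infinity of $H^\pm(\ell_0)$. These two open arcs compactify $\A=\Hy/T$ by circles $\partial_\pm$, and $G$ induces a homeomorphism $\hat g$ of the closed annulus $\overline\A$.

Write $\partial_-\leadsto\partial_+$ if forward orbits go from every neighborhood of $\partial_-$ to every neighborhood of $\partial_+$, and define $\partial_+\leadsto\partial_-$ likewise. At least one of the two relations holds. Otherwise the whole orbit of some open neighborhood of $\partial_-$ misses a neighborhood of $\partial_+$. Its frontier $K\subset\A$ is compact, invariant and nowhere dense, and separates the two circles. The projection of $K$ to $\Sigma$ is also compact, invariant and nowhere dense. By Lemma \ref{lem:full}, the complement of this projection has a connected dense preimage in $\A$. That preimage misses $K$, a contradiction.

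\subsubsection*{Case 1: only one relation holds} Say that it is $\partial_-\leadsto\partial_+$. Put $s_\ell(z,n)=s_{G^n\ell}(G^n(z))$. Every wall is a translate of $\ell_0$, so each sequence $n\mapsto s_\ell(z,n)$ is the sequence of heights of an orbit of $\hat g$. Hence there is $r>0$ such that, for all $z$ and $\ell$,
\begin{equation}\label{eq:oneway}
s_\ell(z,n)\geq r\quad\Longrightarrow\quad s_\ell(z,n')>-r\ \text{ for all }n'\geq n.
\end{equation}

\begin{lemma}\label{lem:walls}
For every generic $x\in\Hy$ there are walls $\ell_k$ such that the half-planes $H^+(\ell_k)$ decrease to a point $\xi(x)\in\partial\Hy$ and, for each $k$, $s_{\ell_k}(x,n)\to+\infty$ as $n\to+\infty$. The point $\xi(x)$ depends only on $x$, and $\xi$ is equivariant under deck transformations.
\end{lemma}
\begin{proof}
For some $N$, a non-empty open set of points of $\A$ goes from height less than $-r$ to height greater than $r$ in $N$ steps. Since $x$ is generic, there are times $n_k\geq0$ with $n_{k+1}>n_k+N$, and walls $\ell_k$, such that
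\[s_{\ell_k}(x,n_k)<-r\quad\text{and}\quad s_{\ell_k}(x,n_k+N)>r.\]
By \eqref{eq:oneway} these walls are distinct, $s_{\ell_k}(x)<r$, and $s_{\ell_k}(x,n)>-r$ for large $n$. Discarding finitely many of them, we have $s_{\ell_k}(x)<0$. Any two of the half-planes $H^+(\ell_k)$ are then nested or disjoint.

A ball of radius $r$ meets at most some number $j$ of walls. So among any $j+2$ of the half-planes $H^+(G^n\ell_k)$, two contain $G^n(x)$ when $n$ is large. Consequently no $j+2$ of the $H^+(\ell_k)$ are pairwise disjoint. By Ramsey's theorem infinitely many are nested, and by local finiteness they decrease to a point at infinity. We keep only these. For $k'>k$ and large $n$, the point $G^n(x)$ is within $r$ of $H^+(G^n\ell_{k'})$, which is separated from $G^n\ell_k$ by at least $k'-k-1$ walls. So $s_{\ell_k}(x,n)\to+\infty$.

Two walls with this last property cannot have disjoint positive half-planes. This gives the uniqueness of $\xi(x)$, and equivariance follows.
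\end{proof}

The deck group fixes no point at infinity, so $\xi$ is not constant. Using a chain in $\widetilde\Omega$, we find a $U$-path $\alpha$ whose endpoints satisfy $\xi(x_1)\neq\xi(x_2)$. After moving $\alpha$ by a deck transformation, there are walls $\ell_1,\ell_2$ with
\[H^+(\ell_1)\subset\operatorname{int}H^-(\ell_0),\qquad H^+(\ell_2)\subset\operatorname{int}H^+(\ell_0),\qquad s_{\ell_i}(x_i,n)\to+\infty.\]
Reversing time and the co-orientation gives a $U$-path $\beta$ with endpoints $y_1,y_2$, and walls $m_1,m_2$ with
\[H^-(m_1)\subset\operatorname{int}H^-(\ell_0),\qquad H^-(m_2)\subset\operatorname{int}H^+(\ell_0),\qquad s_{m_i}(y_i,-n)\to-\infty.\]

Consider the half-planes $L_i=\{s_{G^a\ell_i}\geq r\}$ and $R_i=\{s_{G^{-b}m_i}\leq-r\}$. Let $T^+$ and $T^-$ be the attracting and repelling points of $T$. As $a,b\to\infty$, on the negative side of $\ell_0$ we have $L_1\to T^-$ and $R_1\to T^+$. On the positive side we have $L_2\to T^+$ and $R_2\to T^-$. So for large $a$ and $b$ the pairs $\{L_1,L_2\}$ and $\{R_1,R_2\}$ are linked, and $G^a(\alpha)$ joins $L_1$ to $L_2$.

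The half-planes $H^-(G^{-n}m_i)$ leave every compact set, so $s_{G^{-a-b}m_i}\geq r$ on $\alpha$ when $a+b$ is large. By \eqref{eq:oneway}, $G^a(\alpha)$ avoids $R_1\cup R_2$. Symmetrically, $G^{-b}(\beta)$ joins $R_1$ to $R_2$ and avoids $L_1\cup L_2$. By \eqref{eq:cross}, $U$ is eventually returning.

\subsubsection*{Case 2: both relations hold} We will apply Proposition \ref{prop:crit}. The use of transverse loops along the two boundary circles is inspired by \cite{CT}.

Attach closed collars $C_\pm=\partial_\pm\times[0,\infty)$ to $\overline\A$ and extend $\hat g$ as a product with the identity. We obtain an open annulus $\A'$ with ends $e_\pm$. The circles $\partial_\pm$ have integer rotation numbers. So every orbit in $C_\pm$ converges in both time directions to fixed points, and each of these lies on a ray of fixed points going to $e_\pm$. Choose a maximal isotopy $I$ on $\A'$ corresponding to the lift $G$, and a transverse foliation. The set $\fix(I)$ is a compact subset of $\A$.

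\smallskip
\emph{Step 1: no closed leaf is essential in $\A'$.} Such a leaf would be disjoint from its image, with one side forward invariant and the other backward invariant. It would miss the rays of fixed points. So all fixed points of $C_\pm$, and then all points of $C_\pm$, would lie strictly on the side of $e_\pm$. This is incompatible with one of the two relations.

\smallskip
\emph{Step 2: a strip of leaves containing the collar.} Orbits remain in components of $\dom(I)$, so both collars lie in the same component $D$. Let $F$ be the lift given by $I$ to the universal covering of $D$, and let $\widetilde C$ be a lift of $C_+$. We still write $T$ for the generator of its stabilizer. Trajectories of points near $e_+$ stay in $C_+$, so $F$ preserves $\widetilde C$ and acts there as $G$ does.

Take $z\in\widetilde C$ with $F(z)=T(z)$. A transverse path from $z$ to $F(z)$ projects to a loop $\Gamma_+$. Let $B$ be the union of the leaves in the intervals $[T^n\phi_z,T^{n+1}\phi_z]$, for $n\in\Z$. Index these leaves increasingly as $(\lambda_t)_{t\in\R}$, with $T\lambda_t=\lambda_{t+1}$. The complement of the open strip $B$ is a disjoint union of half-planes bounded by leaves, which we call \emph{gaps}. Each gap is forward or backward invariant. By Step 1, no gap is preserved by a non-zero power of $T$.

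It follows that a point $z'$ with $F(z')=T(z')$ lies in no gap. For any $z'\in\widetilde C$, the sequence $T^{-n}F^n(z')$ converges to such points as $n\to\pm\infty$. So $F^n(z')\in B$ for large $|n|$, and $z'$ lies in no gap. Thus $\widetilde C\subset B$. By compactness of $\partial_+$, the strip $B$ also contains the adjacent lift $N_r$ of the annulus $\{s_{\ell_0}>r\}/T$ for some $r$. We identify $N_r$ with $\{s_{\ell_0}>r\}\subset\Hy$.

The same construction gives a loop $\Gamma_-$ such that the leaves meeting $\Gamma_-$ cover a neighborhood of $\partial_-$.

\smallskip
\emph{Step 3: no leaf meets both $\Gamma_+$ and $\Gamma_-$.} Regard $e_\pm$ as singularities on the sphere $\A'\cup\{e_\pm\}$. The loop $\Gamma_\pm$ is freely homotopic in $D$ to a simple loop around $e_\pm$. Its winding number function $w_\pm$ can thus be normalized to vanish at all singularities except $e_\pm$. The two circles rotate in opposite directions, so $w_+(e_+)=w_-(e_-)=\epsilon\in\{1,-1\}$.

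Suppose that a leaf meets both loops, and apply Lemma \ref{lem:wind}. For each of its two limit sets there is a singularity at which both $w_+$ and $w_-$ take the same values as on that limit set. Indeed, if the limit set is a closed leaf, then by Step 1 it bounds a disk in $\A'$, and this disk misses the essential loops $\Gamma_\pm$. Label the two singularities $\sigma,\sigma'$ so that $\epsilon(w_\pm(\sigma)-w_\pm(\sigma'))>0$ for both signs. Then $\sigma=e_+$ and $\sigma=e_-$, which is absurd.

Hence the projection of $B$ misses a neighborhood of $\partial_-$.

\smallskip
\emph{Step 4: applying the criterion.} Let $p$ be the projection to $\Sigma$ from the part of the covering lying over $D\cap\A$. By Lemma \ref{lem:full}, there is $d$ such that $\widetilde\Omega\cap N_{r+d}$ lies in one component $Y$ of $\widetilde\Omega\cap N_r$. The set $Y$ is $T$-invariant and contained in $B$.

Let $x\in Y$ be generic. If its forward orbit leaves $B$, it enters a forward invariant gap, and we let $L_n(x)$ be this gap for all $n$. Otherwise we put $L_n(x)=L(\lambda_n)$. Define $R_n(x)$ symmetrically, as a backward invariant gap or as $R(\lambda_{-n})$.

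For condition (1), we must check that a generic forward orbit which stays in $B$ enters every $L(\lambda_n)$. Its projection to $\overline\A$ has a limit point outside $\fix(I)$. Otherwise its projection to $\Sigma$ would accumulate only on fixed points, and would not be dense. By Lemma \ref{lem:visit}, its transverse trajectory crosses infinitely many lifts of the leaf through this limit point, all of them in $B$. That leaf meets $\Gamma_+$ finitely many times, so the indices of these lifts tend to infinity, as required.

For condition (2), note that a forward invariant gap entered from $B$ lies in some $L(\lambda_t)$, and that a backward invariant gap from which an orbit reaches $B$ lies in some $R(\lambda_t)$. Distinct gaps are disjoint, and a compact subset of $B$ meets only a bounded interval of leaves $\lambda_t$. Condition (2) follows.

For condition (3), the two relations and Step 3 give generic points $x,y\in Y$ such that $H=L_n(x)$ and $H'=R_n(y)$ are gaps. Join the line $\partial\widetilde C$ to $H$ and to $H'$ by arcs $\gamma$ and $\gamma'$ whose interiors lie in $B\setminus\widetilde C$. For large $k$ the arcs $T^{-k}\gamma'$, $\gamma$, $T^k\gamma'$, $T^{2k}\gamma$ are pairwise disjoint and leave $\partial\widetilde C$ in this order. So $\{H,T^{2k}H\}$ is linked with $\{T^{-k}H',T^kH'\}$. These half-planes are attached to the generic points $x$, $T^{2k}x$, $T^{-k}y$, $T^ky$ of $Y$.

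By Proposition \ref{prop:crit}, $U$ is eventually returning. This completes the proof of Proposition \ref{prop:full} in genus at least two.

\subsection{The torus}\label{sec:torus}

Let $g$ be a full homeomorphism of $\T^2$ with a periodic point $z$. After passing to a power, $z$ is fixed. A characteristic subgroup of $\pi_1(\T^2\setminus\{z\})$ with finite non-abelian quotient $H$ defines a regular covering $\pi:\Sigma'\to\T^2$ branched over $z$. A loop around $z$ is non-trivial in $H$, so $\Sigma'$ has genus at least two. After passing to a further power, $g$ has a lift $g'$ commuting with $H$. It suffices to prove that $g'$ is full, since then $g'$ is mixing and so is its factor $g$.

Let $W\subset\T^2$ be a non-empty periodic open set. Then $W\setminus\{z\}$ is connected and contains a one-holed torus, whose complement is a disk containing $z$. Hence $\pi^{-1}(W)$ is connected and has the genus of $\Sigma'$.

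Fix $q\geq1$. Let $X$ be the $\omega$-limit set under $(g')^q$ of a lift of a generic point of $g^q$. The $H$-translates of $X$ cover $\Sigma'$. So the interior $V$ of $X$ is non-empty, $X=\overline V$, and $(g')^q$ is transitive on $V$. Two translates of $V$ which meet are therefore equal. Their union is $\pi^{-1}(\pi(V))$, which is connected, so $V$ is $H$-invariant and $X=\Sigma'$. Thus $g'$ is totally transitive, and each of its pieces is dense and invariant. The intersection of the $H$-translates of a piece has the form $\pi^{-1}(W)$, so the piece has the genus of $\Sigma'$. This finishes the proof of Proposition \ref{prop:full}.\qed

\subsection{End of the proof}\label{sec:end}

\begin{proposition}\label{prop:count}
Let $f$ be a homeomorphism of a closed surface $S$. Suppose that finitely many pieces have pairwise disjoint orbits whose union is dense. If $f$ has no mixing piece, then $\#\per(f)=\chi(S)$.
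\end{proposition}
\begin{proof}
The map $f$ is non-wandering. Inside each of the given pieces choose a piece $O$ of minimal genus. The orbits of the chosen pieces still have dense union.

Suppose that some $O$ has positive genus. Then $\hat f_O$ is full and not mixing. By Proposition \ref{prop:full} it has no periodic point, and by Lemma \ref{lem:ends}(1) neither does $f$. A homeomorphism of a closed surface with $\chi\neq0$ has a periodic point \cite{Fu}. So $\#\per(f)=0=\chi(S)$.

Otherwise every $\widehat O$ is a sphere, on which $\hat f_O$ has at most two periodic points by Proposition \ref{prop:sphere}. Lemma \ref{lem:ends}(2) gives pairwise disjoint pieces $A_1,\dots,A_k$, permuted by $f$ and with dense union, which are annuli without periodic points. Every periodic point lies in the impression $Z(e)$ of an end $e$ of some $A_i$. If $Z(e)$ is not a point, the prime ends rotation number at $e$ is irrational by Lemma \ref{lem:circle}. So, by Theorem \ref{thm:KLN}(2), an impression which contains a periodic point is cellular and contains exactly one.

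For such an end, $A_i\cup Z(e)$ is a neighborhood of $Z(e)$. Indeed, take an open disk $V\supset Z(e)$, so that $V\setminus Z(e)$ is an annulus. A small closed neighborhood of $e$ in $A_i$ is relatively compact in $V$. It is a closed non-compact subset of $V\setminus Z(e)$ with compact frontier, so it contains a neighborhood of the inner end of this annulus.

Let $\Delta_i$ be the union of $A_i$ with the impressions of its ends which contain periodic points. It is an open annulus, an open disk or a sphere, and it contains exactly $\chi(\Delta_i)$ periodic points. The sets $\Delta_i\subset\overline{A_i}$ are pairwise disjoint. The complement of their union is invariant, contains no periodic point, and has finitely many components. By Theorem \ref{thm:Ko} these components are annular, so they contribute nothing to the Euler characteristic. Hence $\chi(S)=\sum_i\chi(\Delta_i)=\#\per(f)$.
\end{proof}

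\begin{proof}[Proof of Theorem B]
If $S$ is closed and orientable and $f$ preserves orientation, Proposition \ref{prop:count} gives a mixing piece. If $f$ reverses orientation, apply it to $f^2$. Indeed, let $V$ be the interior of the $\omega$-limit set of a generic point of $f$ under $f^2$. Then $V$ and $f(V)$ are equal or disjoint, their union is dense, and their components are pieces of $f^2$.

In the remaining cases let $S'$ be the orientation covering of $S$, with the two lifts of each boundary point identified. It is a closed connected orientable surface with an involution $\iota$ such that $S'/\iota=S$, and $\chi(S')=2\chi(S)$. The map $f$ has an orientation preserving lift $f'$ commuting with $\iota$. We have $\#\per(f')>\chi(S')$. This is immediate if $\chi(S)\leq0$ or if $S$ is the projective plane. If $S$ is the disk, one of the periodic points is interior by Brouwer's theorem, so $f'$ has at least three.

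Let $V$ be the interior of the $\omega$-limit set under $f'$ of a lift of a generic point. Then $V$ and $\iota(V)$ are equal or disjoint, their union is dense, and their components are pieces. By Proposition \ref{prop:count}, $f'$ has a mixing piece. Its projection to $S$ is open.

In all cases we have found $k\geq1$ and the closure $X$ of a non-empty open subset of $S$ such that $f^k(X)=X$ and $f^k|_X$ is mixing. If the interiors of two iterates of $X$ meet, their intersection is open and $f^k$-invariant, hence dense in both, and the iterates are equal. Let $m$ be the least period of $X$. By transitivity the sets $X,\dots,f^{m-1}(X)$ cover $S$. Finally $f^m|_X$ is mixing because one of its powers is.
\end{proof}

\begin{proof}[Proof of Corollary C]
Mixing implies weak mixing, which implies total transitivity. If $f$ is totally transitive, then $m=1$ in Theorem B. This gives (1). A semi-conjugacy to an irrational rotation would map $X$ onto the circle and make a rotation a factor of the mixing map $f^m|_X$. This gives (2). In (3) the map is transitive. If $m>1$, then $\partial X$ separates $S$ and is therefore infinite, while none of its points has a dense orbit. So $m=1$.
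\end{proof}

\end{document}
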